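\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{Thm}{Theorem}[section]
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Prob}[Thm]{Problem}
\theoremstyle{definition}
\newtheorem{Def}[Thm]{Definition}
\newtheorem{Rem}[Thm]{Remark}

\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\op}{\mathrm{op}}
\newcommand{\stmod}{\underline{\mathrm{mod}}\,}
\newcommand{\bA}{\mathbf{A}}
\newcommand{\bB}{\mathbf{B}}
\newcommand{\bE}{\mathbf{E}}
\newcommand{\bM}{\mathbf{M}}

\title[Stably equivalent local algebras]{Infinitely many local symmetric algebras with the same stable module category}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A local algebra is determined by its derived category. We show that a local symmetric algebra is not determined by its stable category, not even up to finitely many possibilities. Over every field that is not algebraic over a finite field, there are infinitely many pairwise non-isomorphic local symmetric algebras of dimension $40$ that are all stably equivalent of Morita type. Over each of them the simple-minded systems fall into infinitely many orbits under the stable Picard group, and only one orbit contains a system that lifts to the derived category. The equivalences come from a general construction, which deforms a stable self-equivalence of a graded algebra into an equivalence between two different algebras.
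\end{abstract}

\maketitle

\section{Introduction}

The stable module category of a self-injective algebra is a quotient of its bounded derived category, and derived equivalent self-injective algebras are stably equivalent of Morita type \cite{Rickard}. How much information is lost in this quotient is a basic question about stable equivalences. If nothing were lost, the Auslander--Reiten conjecture on the number of simple modules would follow for these equivalences. Recovering a derived equivalence from a stable one is also a standard approach to Brou\'e's abelian defect group conjecture.

Chan, Koenig and Liu \cite{CKL} phrased the question as the \emph{liftability problem} for simple-minded systems. Building on work of Asashiba \cite{Asashiba}, they proved that over a representation-finite self-injective algebra (over an algebraically closed field) every simple-minded system lifts to the derived category. For Brauer graph algebras, Li, Chen, Liu and Xing \cite{LCLX} have shown that the images of the simple modules under stable equivalences of Morita type lift after applying a stable self-equivalence.

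Two kinds of failure are known. First, a stable \emph{self}-equivalence need not lift. This happens for some endotrivial modules and for the twists of Dugas \cite{Dugas}, but it does not produce new algebras. Second, some blocks of groups with trivial intersection Sylow subgroups, such as the principal $2$-block of $Sz(8)$, are stably equivalent of Morita type, but not derived equivalent, to their Brauer correspondents \cite{Broue,BZ}. These examples leave two problems open.

\smallskip
{\it The finiteness problem:} Does a class of self-injective algebras under stable equivalence of Morita type consist of finitely many derived equivalence classes?

\smallskip
{\it The local problem:} Are two local self-injective algebras isomorphic if they are stably equivalent of Morita type?

\smallskip
Derived equivalent local algebras are isomorphic, and Linckelmann \cite{Linckelmann} answered the local problem positively for pairs of group algebras of $p$-groups. Our main result answers both problems negatively.

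\smallskip
{\bf Theorem A (\ref{infinite} and \ref{orbits}):} {\it Let $k$ be a field that is not algebraic over a finite field. There are pairwise non-isomorphic local symmetric $k$-algebras $A_0,A_1,A_2,\dots$ of dimension $40$ that are all stably equivalent of Morita type. No two of them are derived equivalent. The simple-minded systems of $A_0$ form infinitely many orbits under the stable Picard group, and exactly one of these orbits contains a liftable system.}
\medskip

We know of no earlier example of even two such local algebras. The source of the equivalences is the following general statement, valid over every field. The algebra $G_b$ in it is obtained from $G$ by adding the cocycle $b$ to the multiplication.

\smallskip
{\bf Theorem B (\ref{flop}):} {\it Let $G=G_0\oplus\cdots\oplus G_a$, with $a\geq1$, be a graded algebra with a symmetrising form supported on $G_a$. Suppose that $G_0$ is a Frobenius algebra with Nakayama automorphism $\nu$, and that $G_1,\dots,G_{a-1}$ are projective $G_0$-bimodules. Then for every normalised cyclic $2$-cocycle $b$ on $G_0$, the algebras $G_b$ and $G_{-b\circ\nu^{-1}}$ are stably equivalent of Morita type.}
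\medskip

The automorphism $\nu$ need not extend to $G$, and it can have infinite order although $G$ is symmetric. Iterating Theorem B therefore moves an algebra inside a family without changing its stable category. The resulting classes are as large as they can be.

\smallskip
{\bf Theorem C (\ref{countable} and \ref{dense}):} {\it Let $k$ be algebraically closed. A self-injective algebra is stably equivalent of Morita type to at most countably many self-injective algebras, up to isomorphism. If $k$ is not algebraic over a finite field, then for every $r\geq1$ there is a family of local symmetric algebras with $r$ moduli in which every class is countable and Zariski dense.}
\medskip

Several ingredients have predecessors. We start from a stable version of the spherical twists of Seidel and Thomas \cite{ST} (see also \cite{AL}). Such stable twists were introduced by Dugas \cite{Dugas} and generalised by Li and Liu \cite{LL}. The cohomological arguments for deforming subalgebras and for their rigidity go back to Page and Richardson \cite{PR,Richardson}, and Rouquier \cite{Rouquier} applied rigidity to stable equivalences. Symmetric Hochschild extensions are studied in \cite{OTY}. Quantum parameters of infinite order were used by Liu and Schulz \cite{LS}, and then by Liu and Xi \cite{LX} to construct an infinite family of algebras of equal dimension that are stably equivalent of Morita type. The algebras in that family are neither local nor self-injective. The new step here is to deform a twist in a direction in which the subalgebra defining it does not deform, and to compute the second algebra that then appears.

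We do not settle the Auslander--Reiten conjecture (see \cite{CX} for a recent discussion). All equivalences constructed here preserve the number of simple modules.

\medskip
Section 2 fixes terminology and restates the two problems. Section 3 proves Theorem B. In Section 4 we construct the examples and prove Theorem A. Section 5 contains Theorem C.

\section{Two problems on liftability, and their background}

Let $k$ be a field. Algebras and modules are finite dimensional, except for those over a polynomial ring $k[s]$ in Section 3. We write $D=\Hom_k(-,k)$. The dual of a bimodule $X$ is a bimodule via $(r\varphi r')(x)=\varphi(r'xr)$. If $A$ is self-injective, then so is $A\otimes_kA^{\op}$. Hence projective $A$-bimodules $Q$ are injective, and the Hochschild cohomology $H^n(A,Q)$ vanishes for $n>0$.

\begin{Def}[\cite{Broue}]
Algebras $A$ and $B$ are \emph{stably equivalent of Morita type}, written $A\sim B$, if there are bimodules ${}_AM_B$ and ${}_BN_A$, projective on either side, with bimodule isomorphisms
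$$M\otimes_BN\simeq A\oplus Q,\qquad N\otimes_AM\simeq B\oplus Q',$$
where $Q$ and $Q'$ are projective bimodules. The group of self-equivalences of $\stmod A$ induced by such bimodules is the \emph{stable Picard group} $\mathrm{StPic}(A)$.
\end{Def}

Let $A$ be self-injective and indecomposable, of Loewy length at least three. A \emph{simple-minded system} (sms) \cite{KL} is a set of objects of $\stmod A$ whose endomorphism rings are division rings, with no non-zero morphisms between different members, and whose extension closure is $\stmod A$. The images of the simple modules under a stable equivalence of Morita type form an sms. We call an sms \emph{liftable} if it is the image of a simple-minded collection (smc) of $D^b(\mathrm{mod}\,A)$, in the sense of \cite{KY}, under the quotient functor to $\stmod A$.

We need two known facts. In both, $A$ and $B$ are non-simple local self-injective algebras with residue field $k$.
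\begin{enumerate}
\item[(F1)] If a stable equivalence of Morita type sends the simple $B$-module to the simple $A$-module, then $A\simeq B$ \cite{Linckelmann}.
\item[(F2)] The basic silting complexes over $A$ are the shifts of $A$ \cite{AI}. Hence the smc's of $A$ are the sets $\{k[n]\}$ \cite{KY}, and $A$ and $B$ are derived equivalent only if they are isomorphic (see also \cite{RZ}).
\end{enumerate}

By (F2), the liftable sms's of such an algebra are the sets $\{\Omega^nk\}$ with $n\in\mathbb Z$. They lie in one orbit of $\mathrm{StPic}(A)$. So for local algebras the liftability problem takes the following form.

\begin{Prob}\label{problem}
Let $A$ be a local self-injective algebra.
\begin{enumerate}
\item Does $\mathrm{StPic}(A)$ act transitively on the sms's of $A$?
\item Does it at least have finitely many orbits?
\end{enumerate}
\end{Prob}

By (F1), non-isomorphic local algebras $B\sim A$ give different orbits. An infinite supply of such $B$ therefore answers Problem \ref{problem} together with both problems of the introduction.

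\section{Stable equivalences and Hochschild extensions}

In this section we prove Theorem B. Throughout, $G=G_0\oplus\cdots\oplus G_a$ is a graded algebra with $a\geq1$, and we put
$$R=G_0,\qquad P=G_1\oplus\cdots\oplus G_{a-1},\qquad I=G_a.$$
We assume:
\begin{enumerate}
\item[(G1)] $G$ has a symmetrising form $t$ that vanishes on $R\oplus P$;
\item[(G2)] $R$ is a Frobenius algebra;
\item[(G3)] $P$ is a projective $R$-bimodule.
\end{enumerate}
By (G1), the map $\iota\mapsto t(\iota\,\cdot\,)|_R$ identifies the $R$-bimodules $I$ and $DR$. Fix a Frobenius form $f\in DR$. It is a free generator of $I$ on either side. The Nakayama automorphism $\nu$ is defined by
\begin{equation}\label{nakayama}
rf=f\nu(r),\qquad\text{that is,}\qquad f(ur)=f(\nu(r)u)\quad(r,u\in R).
\end{equation}
In particular $f\circ\nu=f$.

\begin{Def}
A \emph{normalised cyclic $2$-cocycle} on $R$ is a trilinear form $b$ on $R$ that is invariant under cyclic permutations, vanishes when one argument is $1$, and satisfies
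$$b(r_0r_1,r_2,r_3)-b(r_0,r_1r_2,r_3)+b(r_0,r_1,r_2r_3)-b(r_3r_0,r_1,r_2)=0.$$
We write $b(r,r')$ for the element $b(r,r',-)$ of $DR=I$. The algebra $G_b$ is the vector space $G$ with the product
$$g*g'=gg'+b(g_0,g'_0),$$
where $g_0$ is the component of $g$ in degree $0$.
\end{Def}

The cocycle identity gives associativity on $R$. For triples with an entry in $P\oplus I$ the extra terms vanish, since $I$ annihilates $P\oplus I$ on both sides. We have $t(g*g')=t(gg')$, so $G_b$ is symmetric. It contains the subalgebra $C_b=R\oplus I$, which is a Hochschild extension of $R$ by $DR$. In general $R$ is no longer a subalgebra.

\begin{Thm}\label{flop}
Assume {\rm(G1)--(G3)}. Let $b$ be a normalised cyclic $2$-cocycle on $R$, and put
$$b^\sharp(r,r',r'')=-b(\nu^{-1}r,\nu^{-1}r',\nu^{-1}r'').$$
Then $G_b$ and $G_{b^\sharp}$ are stably equivalent of Morita type.
\end{Thm}

{\it Strategy of proof.} The kernel $M$ of the multiplication map $G\otimes_RG\to G$ induces a stable self-equivalence of $G$. Being projective as a left module, $M$ can be deformed along the deformation of $G$ into $G_b$. The copy of $G$ acting on the right then deforms as a subalgebra of the endomorphism ring. For degree reasons this second deformation is again given by a cocycle on $R$. We read off that cocycle from the component of degree $a$ of the deformed bimodule.

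\begin{Rem}\label{tau}
The Hochschild extensions themselves are isomorphic, via
$$\tau:C_b\to C_{b^\sharp},\qquad r+\iota\mapsto\nu(r)-\iota\circ\nu^{-1}.$$
Thus $G_b$ and $G_{b^\sharp}$ are built from the same two pieces, $C_b$ and $P$. They differ in the way the pieces are glued.
\end{Rem}

\subsection{Proof of Theorem \ref{flop}}

Consider the exact sequence of graded $G$-bimodules
\begin{equation}\label{twist}
0\to M\to G\otimes_RG\to G\to0.
\end{equation}
By (G2) and (G3), $G$ is projective over $R$ on either side. The sequence splits on either side, so $M$ is projective over $G$ on either side. It lives in degrees at most $2a$, and $M_{2a}=I\otimes_RI$.

\begin{Lem}\label{spherical}
The maps $G\to\End_G(M)^{\op}$ and $G\to\End_{G^{\op}}(M)$ given by the right and left actions are injective, and their cokernels are projective $G$-bimodules.
\end{Lem}

\begin{proof}
The hypotheses are left-right symmetric, so we treat the first map only. Applying $\Hom_G(-,M)$ to \eqref{twist} gives an exact sequence of $G$-bimodules
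\begin{equation}\label{homseq}
0\to M\to\Hom_R(G,M)\to\End_G(M)\to0,
\end{equation}
in which $z\in M$ is sent to the map $w\mapsto wz$.

The projection $G\otimes_RG\to(G/R)\otimes_RG$ restricts to an isomorphism of $R$-$G$-bimodules
$$M\simeq(I\otimes_RG)\oplus(P\otimes_RG).$$
So the middle term of \eqref{homseq} is $\Hom_R(G,I\otimes_RG)\oplus Q$, where $Q=\Hom_R(G,P\otimes_RG)$. By (G3), $Q$ is a summand of a sum of copies of $\Hom_R(G,R)\otimes_kG$. The left $G$-module $\Hom_R(G,R)$ is injective by (G2), hence projective. Thus $Q$ is a projective bimodule.

Let $p:G\to I$ be the projection. Composition with $t$ identifies $\Hom_R(G,I)$ with $DG$. So $u\mapsto p(\,\cdot\,u)$ is an isomorphism $G\to\Hom_R(G,I)$ of $G$-$R$-bimodules. As ${}_RG$ is projective, we obtain an isomorphism
$$G\otimes_RG\to\Hom_R(G,I\otimes_RG),\qquad u\otimes v\mapsto\big(w\mapsto p(wu)\otimes v\big).$$
The middle term of \eqref{homseq} is now $(G\otimes_RG)\oplus Q$. By the last formula, the first component of the map from $M$ is the inclusion in \eqref{twist}. Hence there is an exact sequence
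$$0\to Q\to\End_G(M)\xrightarrow{\ \rho\ }G\to0.$$

The identity of $M$ extends to the retraction $u\otimes v\mapsto u\otimes v-uv\otimes1$ of $G\otimes_RG$. This corresponds to the element $w\mapsto1\otimes w-w\otimes1$ of $\Hom_R(G,M)$. Since $p(1)=0$, its first component is $w\mapsto-p(w)\otimes1$, which corresponds to $-1\otimes1$. So $\rho(\mathrm{id}_M)=-1$, and $\End_G(M)$ is the direct sum of the image of $G$ and $Q$.
\end{proof}

Give the variable $s$ the degree $-a$. Finitely generated graded $k[s]$-modules vanish in large degrees, so Nakayama's lemma applies to them. In particular, a graded map between graded free $k[s]$-modules of finite rank is split injective if it is injective modulo $s$.

\begin{Lem}\label{projective}
Let $\mathbf H$ be a graded $k[s]$-algebra that is free of finite rank over $k[s]$.
\begin{enumerate}
\item Every finitely generated graded projective $\mathbf H/s\mathbf H$-module is the reduction of a finitely generated graded projective $\mathbf H$-module.
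\item Let $X$ be a graded $\mathbf H$-module, free of finite rank over $k[s]$. If $X/sX$ is projective over $\mathbf H/s\mathbf H$, then $X$ is projective.
\end{enumerate}
\end{Lem}

\begin{proof}
For a graded free module $F$ of finite rank, the surjection from $\End(F)_0$ to $\End(F/sF)_0$ has nilpotent kernel. So idempotents lift, which gives (1). For (2), choose a projective lift $X'$ of $X/sX$ and a graded map $X'\to X$ that is the identity modulo $s$. It is surjective by Nakayama's lemma, and it is bijective because the ranks over $k[s]$ agree.
\end{proof}

Let $\bA$ be the graded $k[s]$-algebra $G[s]$ with product $gg'+s\,b(g_0,g_0')$. Its fibres at $s=0$ and $s=1$ are $G$ and $G_b$. Choose a graded projective left $\bA$-module $\bM$ with $\bM/s\bM=M$, and put
$$\bE=\End_{\bA}(\bM)^{\op},\qquad E=\bE/s\bE=\End_G(M)^{\op}.$$
We regard $G$ as a subalgebra of $E$.

\begin{Lem}\label{subalgebra}
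There is a graded unital $k[s]$-subalgebra $\bB\subseteq\bE$ that is a direct summand over $k[s]$ and reduces to $G\subseteq E$. It can be identified with $G[s]$, with product $gg'+s\,b'(g_0,g_0')$ for some bilinear map $b':R\times R\to I$.
\end{Lem}

\begin{proof}
Choose a graded $k[s]$-linear map $\phi:G[s]\to\bE$ lifting the inclusion. It is split injective. Suppose that $\circ$ is a graded $k[s]$-bilinear product on $G[s]$, lifting that of $G$, such that
$$\phi(g)\phi(g')-\phi(g\circ g')\in s^n\bE\qquad(g,g'\in G).$$
For $n=1$ the product of $G$ will do. Divide this difference by $s^n$ and reduce modulo $s$. This gives a bilinear map $\delta:G\times G\to E$ of degree $na$. Associativity of $\bE$ yields, modulo $s^{n+1}$,
\begin{multline*}
\phi\big((g\circ g')\circ g''-g\circ(g'\circ g'')\big)\\
\equiv s^n\big(g\delta(g',g'')-\delta(gg',g'')+\delta(g,g'g'')-\delta(g,g')g''\big).
\end{multline*}
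The left hand side vanishes in the free $k[s]$-module $\bE/\mathrm{im}\,\phi$. Hence $\delta$ induces a Hochschild $2$-cocycle with values in $E/G$. By Lemma \ref{spherical} we have $H^2(G,E/G)=0$. So
$$\delta(g,g')=g\eta(g')-\eta(gg')+\eta(g)g'+\gamma(g,g')$$
with $\eta:G\to E$ linear and $\gamma:G\times G\to G$ bilinear. Passing to homogeneous components, we may take both of degree $na$. Lift $\eta$ to $\bE$, and replace $\phi$ by $\phi-s^n\eta$ and $\circ$ by $\circ+s^n\gamma$. The difference now lies in $s^{n+1}\bE$.

For large $n$, the module $s^n\bE$ vanishes in all non-negative degrees. So after finitely many steps $\phi$ is multiplicative. Put $\bB=\mathrm{im}\,\phi$. The element $\phi(1)-1$ lies in $s\bE$ and has degree $0$, so it is nilpotent. Thus $1$ is a polynomial in $\phi(1)$ without constant term, and $1\in\bB$.

Finally, for homogeneous $g,g'$ the coefficient of $s^n$ in $g\circ g'$ is an element of $G$ of degree $\deg g+\deg g'+na$. For $n\geq1$ it can be non-zero only if $n=1$ and $g,g'\in R$, and then it lies in $I$.
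\end{proof}

Now $\bM$ is a graded $\bA$-$\bB$-bimodule that reduces to the bimodule $M$. Put $B=\bB/(s-1)\bB$.

\begin{Lem}\label{identify}
The algebra $B$ is isomorphic to $G_{b^\sharp}$.
\end{Lem}

\begin{proof}
The components of degree $0$ of $\bA$ and $\bB$ both have underlying space $R\oplus sI$. Setting $s=1$ identifies them with $C_b$ and with the subalgebra $C'=R\oplus I$ of $B$. The component $\bM_a$ is a $C_b$-$C'$-bimodule. Since $M$ lives in degrees at most $2a$, we have $\bM_{2a}=M_{2a}=I\otimes_RI$, and there is an exact sequence
$$0\to s(I\otimes_RI)\to\bM_a\to M_a\to0.$$
The map $d:I\to M_a$ given by $d\iota=1\otimes\iota-\iota\otimes1$ is an injective map of $R$-bimodules. Let $X\subseteq\bM_a$ be the preimage of $dI$. It is a $C_b$-$C'$-subbimodule. Choose $z\in X$ lifting $df$.

For $\iota\in I$ the products $\iota z$ and $z\iota$ lie in $\bM_{2a}$, so they can be computed in $M$. As $I^2=0$, we get
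\begin{equation}\label{sign}
(s\iota)z=s(\iota\otimes f),\qquad z(s\iota)=-s(f\otimes\iota).
\end{equation}
Thus $c\mapsto cz$ maps $sI$ bijectively to $s(I\otimes_RI)$, and it induces the bijection $r\mapsto d(rf)$ from $R$ to $dI$. So $z$ is a free generator of $X$ over $C_b$. In the same way it is a free generator over $C'$. The formula $cz=z\sigma(c)$ therefore defines an algebra isomorphism $\sigma:C_b\to C'$.

By \eqref{nakayama}, $\sigma$ induces $\nu$ modulo $I$. For $\iota=rf$ we have $\iota\otimes f=f\otimes\nu(r)f$, so \eqref{sign} gives $\sigma(\iota)=-\nu(r)f$. Moreover,
$$(\nu(r)f)(u)=f(u\nu(r))=f(\nu^{-1}(u)r)=\iota(\nu^{-1}u).$$
Hence $\sigma(\iota)=-\iota\circ\nu^{-1}$.

Let $\tau$ be as in Remark \ref{tau}. Then $\sigma\tau^{-1}:C_{b^\sharp}\to C'$ is an isomorphism that is the identity on $I$ and modulo $I$. In both $G_{b^\sharp}$ and $B$, the subalgebra $R\oplus I$ acts on $P$ through $R$, and the product $P\times P\to P\oplus I$ is that of $G$. So extending $\sigma\tau^{-1}$ by the identity of $P$ gives an isomorphism $G_{b^\sharp}\to B$.
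\end{proof}

We can now finish the proof. By Lemma \ref{projective}(2), $\bM$ is projective over $\bB$. Hence $\End_{\bB^{\op}}(\bM)$ is free over $k[s]$ and reduces to $\End_{G^{\op}}(M)$. By Lemma \ref{spherical}, the maps
$$\bB\to\End_{\bA}(\bM)^{\op},\qquad\bA\to\End_{\bB^{\op}}(\bM)$$
are injective modulo $s$. So they are injective, with cokernels that are free over $k[s]$. Apply Lemma \ref{projective}(2) to the enveloping algebras of $\bB$ and $\bA$ over $k[s]$. Together with Lemma \ref{spherical}, it shows that both cokernels are projective bimodules.

Put $A=G_b$ and $L=\bM/(s-1)\bM$. Endomorphism rings of projective modules commute with specialisation. So $L$ is an $A$-$B$-bimodule, projective on either side, and
$$\End_A(L)\simeq B\oplus Q',\qquad\End_{B^{\op}}(L)\simeq A\oplus Q''$$
as bimodules, with $Q'$ and $Q''$ projective. The algebra $A$ is symmetric, and so is $B$ by Lemma \ref{identify}. Therefore $\Hom_A(L,A)\simeq DL\simeq\Hom_{B^{\op}}(L,B)$. This bimodule is projective on either side, and
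$$DL\otimes_AL\simeq B\oplus Q',\qquad L\otimes_BDL\simeq A\oplus Q''.$$
This proves Theorem \ref{flop}. \qed

\section{Sms's and local algebras}

In this section we prove Theorem A. We first define the algebras and state the results. The isomorphism problem is treated in a separate subsection.

Let $m\geq2$. For distinct $i,j\in\{1,\dots,m\}$ choose $q_{ij}\in k\setminus\{0,-1\}$ with $q_{ij}q_{ji}=1$, and put $\theta_i=\prod_{j\neq i}q_{ij}$. Let
$$R=k\langle x_1,\dots,x_m\rangle/(x_i^2,\ x_ix_j-q_{ij}x_jx_i).$$
This algebra has a basis of $2^m$ ordered monomials. Denote by $\varepsilon$, $\xi_i$ and $f$ the coefficients of $1$, $x_i$ and $\omega=x_1\cdots x_m$, respectively. Then $f$ is a Frobenius form, and \eqref{nakayama} gives $\nu(x_i)=\theta_i^{-1}x_i$. We have
\begin{equation}\label{leibniz}
\xi_i(rr')=\varepsilon(r)\xi_i(r')+\xi_i(r)\varepsilon(r').
\end{equation}
In particular, $\xi=\xi_1+\cdots+\xi_m$ satisfies $\xi(rr')=\xi(r'r)$.

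Let $U=RyR$ be the free $R$-bimodule on a generator $y$, and let $u\mapsto\bar u$ be the bimodule map $U\to R$ with $\bar y=1$. Put
$$G=R\oplus U\oplus DU\oplus DR,$$
with the summands in degrees $0,1,2,3$. Products with elements of $R$ are given by the bimodule structures. For $u,u',u''\in U$, $\varphi\in DU$ and $r\in R$, set
$$(uu')(u'')=\xi(\bar u\,\bar u'\,\bar u''),\qquad(u\varphi)(r)=\varphi(ru),\qquad(\varphi u)(r)=\varphi(ur).$$
These products are $R$-balanced bimodule maps. Both $(uu')u''$ and $u(u'u'')$ are the functional $r\mapsto\xi(\bar u\,\bar u'\,\bar u''r)$. So $G$ is an associative graded algebra. Evaluating the component in $DR$ at $1$ is a symmetrising form. The bimodule $DU$ is free on the generator $y^*$ defined by $y^*(ryr')=f(r)f(r')$. Thus (G1)--(G3) hold with $a=3$.

For $\beta\in(k^\times)^m$ put
$$b_\beta(r,r',r'')=\sum_{i=1}^m\beta_i\,\xi_i(r)\xi_i(r')\xi_i(r'').$$
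This form is cyclic and normalised. To check the cocycle identity for the $i$-th summand, let $T_j=\varepsilon(r_j)\prod_{l\neq j}\xi_i(r_l)$. By \eqref{leibniz}, the alternating sum is
$$(T_0+T_1)-(T_1+T_2)+(T_2+T_3)-(T_3+T_0)=0.$$

\begin{Def}
We put $A(\beta)=G_{b_\beta}$.
\end{Def}

This is a local symmetric algebra with residue field $k$. Its dimension is $2^{m+1}+2^{2m+1}$, and its socle is spanned by $\varepsilon\in DR$.

\begin{Thm}\label{family}
Let $\beta,\beta'\in(k^\times)^m$.
\begin{enumerate}
\item $A(\beta)\sim A(-\theta_1^3\beta_1,\dots,-\theta_m^3\beta_m)$.
\item If $A(\beta)\simeq A(\beta')$, then $\beta'$ is proportional to a permutation of $\beta$.
\end{enumerate}
\end{Thm}

For $m=2$ this gives the first part of Theorem A.

\begin{Cor}\label{infinite}
Suppose that $q\in k^\times$ is not a root of unity. Take $m=2$ and $q_{12}=q$, and put
$$A_n=A\big((-q^3)^n,(-q^{-3})^n\big)\qquad(n\geq0).$$
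These are local symmetric algebras of dimension $40$, and they are all stably equivalent of Morita type. No two of them are isomorphic or derived equivalent.
\end{Cor}

\begin{proof}
Here $(\theta_1,\theta_2)=(q,q^{-1})$, so $A_n\sim A_{n+1}$ by Theorem \ref{family}(1). By Theorem \ref{family}(2), the set $\{\beta_1/\beta_2,\beta_2/\beta_1\}=\{q^{6n},q^{-6n}\}$ is an isomorphism invariant. It determines $n$. The assertion on derived equivalence follows from (F2).
\end{proof}

Such a $q$ exists exactly when $k$ is not algebraic over a finite field. The next statement completes Theorem A and answers both parts of Problem \ref{problem}.

\begin{Cor}\label{orbits}
The group $\mathrm{StPic}(A_0)$ has infinitely many orbits on the sms's of $A_0$, and exactly one orbit contains a liftable sms.
\end{Cor}

\begin{proof}
Choose stable equivalences of Morita type $\Phi_n:\stmod A_n\to\stmod A_0$. Each $\{\Phi_n(k)\}$ is an sms. If $\Psi\in\mathrm{StPic}(A_0)$ sends $\Phi_n(k)$ to $\Phi_l(k)$, then $\Phi_l^{-1}\Psi\Phi_n$ preserves the simple module. So $A_n\simeq A_l$ by (F1), and $n=l$. By (F2), the liftable sms's all lie in the orbit of $\{k\}$.
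\end{proof}

\begin{Rem}
(1) Mutation of a one-element sms only applies a power of $\Omega$ (see \cite[Section 4]{CKL}). So mutations and stable self-equivalences of Morita type together still leave infinitely many classes of sms's. Over a representation-finite algebra, mutations alone act transitively \cite[Section 5]{CKL}.

(2) Suppose that $k$ is infinite and algebraic over a finite field. Then $q^6$ can have arbitrarily large order $\ell$. The same proof gives at least $\ell/2$ pairwise non-isomorphic local symmetric algebras of dimension $40$ in one class.
\end{Rem}

\subsection{Proof of Theorem \ref{family}}

Since $\xi_i\circ\nu^{-1}=\theta_i\xi_i$, part (1) is Theorem \ref{flop}. For part (2) we may assume that $k$ is algebraically closed. We shall show that an isomorphism can be chosen to preserve a certain grading, and we start by examining graded isomorphisms.

Give each $x_i$ the \emph{weight} $3$ and $y$ the weight $2$. A functional supported on the component of weight $w$ of $R$ or $U$ is given the weight $9-w$. The trilinear forms $b_\beta$ and $\xi(\bar u\,\bar u'\,\bar u'')$ are both supported in total weight $9$. So the weights define a $\mathbb Z$-grading of $A(\beta)$, in which the socle has weight $9$. The elements of weights congruent to $0$, $2$ and $1$ modulo $3$ span $R\oplus DR$, $U$ and $DU$, respectively. The component of weight $2$ is $ky$, and the component of lowest weight in $DU$ is $ky^*$.

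The following identities hold in $A(\beta)$ for every lift $\tilde x_i=x_i+\iota$ with $\iota\in DR$:
\begin{equation}\label{relations}
\tilde x_i^{\,3}=\beta_i\,\varepsilon,\qquad y\,\tilde x_i\,y^2=\varepsilon,\qquad(y\omega)\,y^*=f,\qquad(\omega y\omega)\,y^*=\varepsilon.
\end{equation}
Indeed, $x_i*x_i=\beta_i\xi_i$, and $\xi_ix_i=\varepsilon$ by \eqref{leibniz}. The terms of $\tilde x_i^{\,3}$ involving $\iota$ vanish, because $(DR)^2=0$ and $x_iRx_i=0$ in $R$. The second product does not depend on $\iota$, and it is the functional $r\mapsto\xi(x_ir)=\varepsilon(r)$. The last two identities follow from the definition of $y^*$. The third one shows that $DR=U\cdot DU$.

\begin{Lem}\label{graded}
Let $h:A(\beta)\to A(\beta')$ be an isomorphism preserving weights. Then $h$ preserves $U$, $DU$ and $DR$. There are a permutation $\pi$ and scalars $\alpha,\kappa,\mu\in k^\times$ such that, for all $i$,
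$$h(x_i)\in\alpha x_{\pi(i)}+DR,\qquad h(y)=\kappa y,\qquad h(\varepsilon)=\mu\varepsilon,$$
and
$$\kappa^3\alpha=\mu,\qquad\alpha^3\beta'_{\pi(i)}=\mu\beta_i.$$
\end{Lem}

\begin{proof}
Considering weights modulo $3$, we see that $h$ preserves $R\oplus DR$, $U$ and $DU$. So it preserves $DR=U\cdot DU$, and it induces a weight preserving automorphism of $R$. In $R$ we have
$$\Big(\sum_ic_ix_i\Big)^2=\sum_{i<j}c_ic_j(1+q_{ji})x_ix_j.$$
As $q_{ji}\neq-1$, the only elements of weight $3$ with square zero are the multiples of the $x_i$. Hence $h(x_i)\in\alpha_ix_{\pi(i)}+DR$ for a permutation $\pi$ and scalars $\alpha_i\neq0$. The lines $ky$ and $k\varepsilon$ are preserved, which defines $\kappa$ and $\mu$.

Applying $h$ to the second identity in \eqref{relations} gives $\kappa^3\alpha_i=\mu$. So all $\alpha_i$ are equal. Applying $h$ to the first identity gives the remaining equation.
\end{proof}

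The weights define a homomorphism from $k^\times$ to the linear algebraic group $\mathrm{Aut}\,A(\beta)$. It is a closed embedding, because the weights $2$ and $3$ both occur. Let $T_\beta$ be its image.

\begin{Lem}\label{torus}
$T_\beta$ is a maximal torus of $\mathrm{Aut}\,A(\beta)$.
\end{Lem}

\begin{proof}
Let $S$ be a torus containing $T_\beta$, and let $h\in S$. Then $h$ commutes with $T_\beta$, so it preserves weights and Lemma \ref{graded} applies. The homomorphism $h\mapsto\pi$ from the divisible group $S$ to a finite group is trivial. So $\alpha^3=\mu=\kappa^3\alpha$. With $\lambda=\alpha/\kappa$ this gives $\alpha=\lambda^3$, $\kappa=\lambda^2$ and $\mu=\lambda^9$.

After multiplying $h$ by an element of $T_\beta$ we may thus assume that $\alpha=\kappa=\mu=1$. Then $h$ induces the identity on $R=(R\oplus DR)/DR$ and fixes $y$, so it is the identity on $U$. It preserves $ky^*$, and the last identity in \eqref{relations} forces $h(y^*)=y^*$. So $h$ is also the identity on $DU$ and on $DR=U\cdot DU$. It follows that $(h-1)^2=0$. Since $h$ is semisimple, $h=1$.
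\end{proof}

Now let $h:A(\beta)\to A(\beta')$ be any isomorphism. By Lemma \ref{torus}, both $hT_\beta h^{-1}$ and $T_{\beta'}$ are maximal tori of $\mathrm{Aut}\,A(\beta')$, so they are conjugate. After composing $h$ with an automorphism we may assume that they are equal. Then $h$ either preserves all weights or reverses their signs. Both socles have weight $9$, so $h$ preserves weights. Lemma \ref{graded} gives $\beta'_{\pi(i)}=\mu\alpha^{-3}\beta_i$ for all $i$. This proves Theorem \ref{family}. \qed

\section{Stable equivalences and families of algebras}

We now prove Theorem C. In this section $k$ is algebraically closed. The upper bound is an application of the rigidity theorem for subalgebras \cite{Richardson}, whose short proof we include.

\begin{Prop}\label{countable}
Let $A$ be self-injective and let $M$ be a projective $A$-module. Up to isomorphism, there are only finitely many self-injective algebras $B$ such that some $A$-$B$-bimodule structure on $M$ induces a stable equivalence of Morita type. In particular, there are at most countably many isomorphism classes of self-injective algebras $B$ with $B\sim A$.
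\end{Prop}

\begin{proof}
Let $B$ be such an algebra, and put $E=\End_A(M)^{\op}$. Consider the stable categories of $B$-$B$-bimodules and of $A$-$B$-bimodules that are projective as right $B$-modules. The functor $M\otimes_B-$ is an equivalence between them, with inverse $N\otimes_A-$.

On bimodules, this functor has the right adjoint $\Hom_A(M,-)$, which preserves projectivity on the right. It also preserves projective bimodules, because $\Hom_A(M,A)$ is an injective, hence projective, left $B$-module. So the adjunction descends to the stable categories, and its unit $B\to E$ is a stable isomorphism of bimodules. The unit is injective, since $B$ is a summand of $N\otimes_AM$. Therefore $E/B$ is a projective $B$-bimodule.

The unital subalgebras of $E$ form a closed subscheme $\mathcal V$ of a finite union of Grassmannians. The group $E^\times$ acts on it by conjugation. The tangent space of $\mathcal V$ at $B$ is the space of derivations $B\to E/B$, and the image of the differential of the orbit map consists of the inner derivations. Since $H^1(B,E/B)=0$, the orbit of $B$ is open. The noetherian scheme $\mathcal V$ has only finitely many open orbits. This proves the first assertion. The second follows because there are only countably many projective $A$-modules up to isomorphism.
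\end{proof}

By Theorem \ref{family}(2), the isomorphism class of $A(\beta)$ determines the point $[\beta]\in\mathbb P^{m-1}$ up to finitely many choices. In this sense the family has $m-1$ moduli.

\begin{Thm}\label{dense}
Suppose that $k$ is not algebraic over a finite field, and let $m\geq2$. The $q_{ij}$ can be chosen so that for every $\beta\in(k^\times)^m$ the set
$$\{[\beta']\in\mathbb P^{m-1}:A(\beta')\sim A(\beta)\}$$
is countable and Zariski dense.
\end{Thm}

\begin{proof}
Countability follows from Proposition \ref{countable} and Theorem \ref{family}(2).

The field $k$ contains $\mathbb Q$ or a rational function field over a finite field. So we can choose the $q_{ij}$ with $i<j$ multiplicatively independent, for instance as distinct primes or distinct monic irreducible polynomials. By Theorem \ref{family}(1), the set in question contains the orbit of $[\beta]$ under the cyclic group generated by $[\theta_1^3:\cdots:\theta_m^3]$ in the torus $(k^\times)^m/k^\times$.

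A character of this torus is given by integers $n_1,\dots,n_m$ with sum zero. Its value on the generator is
$$\prod_i\theta_i^{3n_i}=\prod_{i<j}q_{ij}^{3(n_i-n_j)}.$$
This equals $1$ only if all $n_i$ are equal, and hence zero. So the cyclic group lies in no proper closed subgroup of the torus, and its orbits are dense.
\end{proof}

\begin{Rem}
(1) If $k$ is uncountable, the family meets uncountably many classes, but no non-constant rational function on $\mathbb P^{m-1}$ is constant on them.

(2) By Proposition \ref{countable}, the least dimension of a bimodule inducing $A_0\sim A_n$ tends to infinity with $n$. So the size of a stable equivalence of Morita type cannot be bounded in terms of the dimensions of the two algebras.

(3) We have not determined the classes exactly. For $m=2$ and $k=\mathbb C$ with $|q|\neq1$, the equivalences found here identify parameters $\beta_1/\beta_2$ having the same image in the elliptic curve $\mathbb C^\times/q^{6\mathbb Z}$. We do not know whether the stable category determines this image up to finitely many choices.
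\end{Rem}

\end{document}
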